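\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\let\le\leqslant \let\ge\geqslant \let\phi\varphi
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\EE{\mathbb E}\def\OO{\mathcal O}\def\SP{\mathcal S}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\theoremstyle{remark}
\newtheorem*{REM*}{Remark}
\theoremstyle{plain}
\newtheorem*{COR*}{Corollary}
\newtheorem*{LEM*}{Lemma}
\newtheorem{PROP}{Proposition}[section]
\newtheorem{THM}{Theorem}[section]
\numberwithin{equation}{section}

\title[Commutative models and covolumes of lattices]
{Commutative models of representations and covolumes of lattices:
the conjectures of Rodriguez Villegas and Bost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\noindent UDC 511.2
\maketitle
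\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

The logarithmic lattice $\Lambda$ of a number field $L$ of degree $n$ is the
image of its group of units under the map $\ell(a)=(n_v\log|a|_v)_v$, where $v$
runs over the places of $L$ and $n_v$ is the local degree. For
$\omega\in\bigwedge^j\Lambda$, let $\|\omega\|_1$ be the sum of the absolute
values of the coordinates of $\omega$. Sharpening a question of Bertrand
\cite{Be}, Rodriguez Villegas conjectured (see \cite{CFS}) that there are
absolute constants $c_0>0$ and $c_1>1$ such that
\begin{equation}\label{RV}
\|\omega\|_1\ge c_0c_1^{\,j}\qquad\text{for all }\omega\ne0 .
\end{equation}
For a decomposable vector $\omega=\ell(a_1)\wedge\dots\wedge\ell(a_j)$, the
left-hand side is the regulator $\Delta(U)$ of the subgroup $U$ generated by
$a_1,\dots,a_j$; for this form of the conjecture, with $S$-units allowed, see
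\cite{AV}. The case $j=1$ is Lehmer's problem. The case of maximal $j$ is
Zimmert's theorem \cite{Zi}.

Between these extremes, the inequality for subgroups was known for units of
totally real fields \cite{Po,CF}, for subgroups containing the relative units
of an extension of large relative degree \cite{FS,CFS}, and for ranks that are
small compared with $n$ \cite{AD1,AD2}. To our knowledge, it was open, for
example, for a general subgroup of half the maximal rank in a totally complex
field.

In this paper we prove the conjecture for subgroups in all ranks except
Lehmer's. Namely, for every number field $L$ and every finitely generated
subgroup $U\subset L^*$ of rank $j\ge2$,
\begin{equation}\label{main1}
\Delta(U)\ge c\,j^{-5}\varkappa^{\,j},\qquad
\varkappa=\pi\sqrt{2/e}=2.694\ldots,
\end{equation}
with an absolute constant $c>0$ (Theorem~\ref{T:sub}). Since $\varkappa>2$, the
relative regulator of Berg\'e and Martinet \cite{BM} grows exponentially with
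the relative rank. Friedman and Skoruppa \cite{FS} obtained exponential growth
for extensions of sufficiently large relative degree.

Nondecomposable vectors lead to another open problem. For a Euclidean lattice
$E$, or a Hermitian vector bundle over a ring of integers, let $\mu_{\max}(E)$
be its maximal slope. Bost conjectured in 1997 (see \cite{BC}) that
\begin{equation}\label{main2}
\mu_{\max}(E\otimes F)=\mu_{\max}(E)+\mu_{\max}(F),
\end{equation}
or, equivalently, that a tensor product of semistable bundles is semistable.
This equality was known up to an error of the order of the logarithm of the
rank \cite{Ch,An,GR,BC}, for $\rk E\cdot\rk F\le9$ \cite{BC}, and under
symmetry assumptions, see \cite{CN}. We prove \eqref{main2} in full
(Theorem~\ref{T:Bost}). We then obtain, for every $j\ge2$, a lower bound for
$\|\omega\|_1$ that is valid for all nonzero $\omega$ and depends only on $j$
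(Theorem~\ref{T:all}). Two cases of \eqref{RV} are not settled here: $j=1$, and
the exponential dependence on $j$ for nondecomposable vectors.

Part of our argument is stated in the language of the paper of Vershik and Graev \cite{VG} on current
groups. They diagonalize a commutative subgroup, so that the invariant norm of
a representation becomes an $L^2$ norm with an explicit weight, and call the
result a commutative model. A special role in their construction is played by
the diagonal currents $\epsilon(x)$ with $\int\log|\epsilon|=0$, which preserve
their infinite-dimensional Lebesgue measure.

We take as the base space the set of places of $L$. By the product formula,
$L^*$ is then a group of such currents, and the height is, up to a factor, the
squared norm of a cocycle with values in a sum of special representations of
$O(3,1)$. The commutative model gives the two inequalities needed to count
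points of $L^*$. The count is invariant under all real diagonal currents, and
averaging over them gives \eqref{main1}. For \eqref{main2} there is an analogy with the method
of \cite{VG}. In the commutative model of a
representation of the symmetric group, the integral structure differs from the
invariant norm by a product density. Most factors of this product are close to
$1$, and this removes the error term.

Several other ingredients have predecessors. The count refines that of Loher
and Masser \cite{LM}, and follows the scheme of the Elias--Bassalygo bound for
codes. Regularized energies were applied to heights in \cite{FR}. The reduction
of \eqref{main2} to invariant theory follows \cite{Ch,BC}; the new point is to
use the whole lattice of invariants instead of a single invariant.

The appendices contain a version of the estimate for Euclidean covolumes and
remarks on sharpness.

\section{Preliminary definitions and formulas}

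\subsection{The logarithmic map}

Let $X$ be the set of all places of $L$. The absolute value $|\cdot|_v$ extends
the ordinary or the $p$-adic absolute value of $\QQ$, and $n_v=[L_v:\QQ_v]$.
The map $\ell$ sends $L^*$ to the space $\RR^{(X)}$ of finitely supported
functions on $X$. If $h$ is the absolute logarithmic Weil height, then
$$
\sum_v\ell(a)_v=0,\qquad \|\ell(a)\|_1=2n\,h(a).
$$
Put $d(a,b)=\frac12\|\ell(a)-\ell(b)\|_1=n\,h(a/b)$. The product formula,
applied to $a$, $b$, and $a-b$, gives
\begin{equation}\label{prod}
d(a,b)=-\sum_v n_v\log\frac{|a-b|_v}{\max(|a|_v,|b|_v)}
\qquad\text{for }a\ne b .
\end{equation}

If $U\subset L^*$ is finitely generated of rank $j$, then $\ell(U)$ is a
lattice in a $j$-dimensional subspace $W\subset\RR^{(X)}$. The kernel of $\ell$
on $U$ is the torsion subgroup; we denote its order by $w(U)$. For a basis
$y_1,\dots,y_j$ of $\ell(U)$, put
$$
\Delta(U)=\|y_1\wedge\dots\wedge y_j\|_1
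=\sum_{I\subset X,\ |I|=j}\bigl|\det(y_{i,v})_{i\le j,\,v\in I}\bigr| .
$$

\subsection{Two known inequalities}

Amoroso and David \cite{AD1} proved that multiplicatively independent numbers
$a_1,\dots,a_k\in L^*$ satisfy
$h(a_1)\cdots h(a_k)\ge c(k)\,n^{-1}(\log3n)^{-\theta(k)}$, where $c(k)>0$ and
$\theta(k)$ depend only on $k$. Hence, for every $\varepsilon>0$ and all
linearly independent $y_1,\dots,y_k\in\ell(L^*)$,
\begin{equation}\label{AD}
\|y_1\|_1\cdots\|y_k\|_1\ge c(k,\varepsilon)\,n^{k-1-\varepsilon}.
\end{equation}

By Minkowski's second theorem, a Euclidean lattice of rank $k$ contains
independent vectors with
\begin{equation}\label{Mink}
|y_1|\cdots|y_k|\le k^{k/2}\covol .
\end{equation}

\subsection{Hermitian bundles and slopes}

A Hermitian bundle over a number field $K$ is a finitely generated projective
$\OO_K$-module $E$ with a conjugation-invariant family of Hermitian norms on
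the spaces $E\otimes_\sigma\CC$, $\sigma:K\to\CC$. Its slope is
$\mu(E)=\widehat{\deg}\,E/([K:\QQ]\rk E)$, where $\widehat{\deg}$ is the
Arakelov degree. For $K=\QQ$, we have $\mu(E)=-(\log\covol E)/\rk E$. The
maximum of the slopes of nonzero subbundles is denoted by $\mu_{\max}(E)$, and
$E$ is semistable if $\mu_{\max}(E)=\mu(E)$.

We use the following standard facts; see \cite[Appendix A]{Bo} and \cite{BC}.

1) The degree is additive for a saturated subbundle and its quotient. Moreover,
$\mu(E\otimes F)=\mu(E)+\mu(F)$ and $\mu(E^\vee)=-\mu(E)$.

2) Neither $\mu$ nor $\mu_{\max}$ changes under a finite extension of $K$.

3) If $E$ and $F$ are semistable and there is a nonzero \emph{contraction}
$E\to F$, i.e., an $\OO_K$-linear map of norm at most $1$ for every $\sigma$,
then $\mu(E)\le\mu(F)$.

4) Among the subbundles of maximal slope there is a unique largest one. Hence
$E$ is semistable if a group of isometric automorphisms of $E$ acts irreducibly
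on $E\otimes K$.

\section{The commutative model of the special representation of $O(3,1)$}

\subsection{The norm and the logarithmic energy}

In the commutative model \cite[\S3.5]{VG}, the special representation of
$O(3,1)$ acts in the space $\mathcal H_0$ of functions on $\RR^2=\CC$ with
$\overline{\phi(\xi)}=\phi(-\xi)$ and with the norm
$$
\|\phi\|^2=\frac1{2\pi}\int_{\RR^2}|\phi(\xi)|^2\,|\xi|^{-2}\,d\xi .
$$
Diagonal elements act by the operators
$T_\epsilon\phi(\xi)=\phi(\bar\epsilon\xi)$, $\epsilon\in\CC^*$. For measures
on $\CC$, put
$$
\widehat\nu(\xi)=\int e^{i\langle\xi,z\rangle}d\nu(z),\qquad
\mathcal E(\nu,\nu')=\iint\log|z-z'|\,d\nu(z)\,d\nu'(z').
$$

\begin{PROP}\label{P:energy}
Let $\nu$ be a real signed measure with compact support and total mass zero,
for which the integral $\mathcal E(\nu,\nu)$ converges absolutely. Then
$\|\widehat\nu\|^2=-\mathcal E(\nu,\nu)$.
\end{PROP}

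Indeed, $-\log|z|=\frac12\int_0^\infty(e^{-t|z|^2}-e^{-t})\,t^{-1}dt$, and for
fixed $z$ the integrand has constant sign. So we may integrate first with
respect to $\nu\otimes\nu$. The term $e^{-t}$ disappears, and the other term
gives $(4\pi t)^{-1}\int e^{-|\xi|^2/4t}|\widehat\nu(\xi)|^2d\xi$. Integration
in $t$ now yields $\|\widehat\nu\|^2$.

\subsection{The cocycle on diagonal currents}

Let $\sigma_r$ be the uniform probability measure on the circle $|z|=r$. Its
potential is $\log\max(|z|,r)$, so that
$\|\widehat\sigma_r-\widehat\sigma_{r'}\|^2=|\log(r/r')|$. With
$y\in\RR^{(X)}$ we associate the diagonal current $\epsilon(v)=e^{y_v}$ and the
value of the cocycle
$$
b(y)=\bigl(T_{\epsilon(v)}\widehat\sigma_1-\widehat\sigma_1\bigr)_{v\in X}
\in\bigoplus_{v\in X}\mathcal H_0 .
$$
Then $\|b(y)-b(y')\|^2=\|y-y'\|_1$.

For a bounded random vector $Y$ in a finite-dimensional subspace of
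$\RR^{(X)}$, put
$$
D(Y)=\tfrac12\,\EE\|Y-Y'\|_1,
$$
where $Y'$ is an independent copy of $Y$. This quantity does not change when
$Y$ is translated by any real vector.

\begin{PROP}\label{P:concave}
If the law of $Y$ is the mixture of the laws of $Y_\tau$ with respect to a
probability measure $P$, then $\int D(Y_\tau)\,dP(\tau)\le D(Y)$.
\end{PROP}

Indeed, $D(Y)=\EE\|b(Y)-\EE b(Y)\|^2$ is a variance, and the mean of the
conditional variances does not exceed the variance.

\subsection{Projection to radial functions}

The next inequality is a slightly weakened form of an inequality of Remak
\cite{Re}.

\begin{PROP}\label{P:Remak}
For distinct points $z_1,\dots,z_k\in\CC^*$,
$$
\sum_{i\ne l}\log\frac{|z_i-z_l|}{\max(|z_i|,|z_l|)}\le k\log(ek).
$$
\end{PROP}

\begin{proof}
Let $\nu_i$ be the uniform probability measure on the circle
$|z-z_i|=|z_i|/k$, let $\nu=\sum\nu_i$, and let $\bar\nu$ be the average of
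$\nu$ over rotations about $0$. These measures have locally bounded potentials,
and
$$
\mathcal E(\nu,\bar\nu)=\mathcal E(\bar\nu,\bar\nu)
=\iint\log\max(|z|,|z'|)\,d\nu\,d\nu .
$$
Proposition~\ref{P:energy}, applied to $\nu-\bar\nu$, gives
$$
\mathcal E(\nu,\nu)\le\mathcal E(\bar\nu,\bar\nu)
\le\sum_{i,l}\log\max(|z_i|,|z_l|)+k^2\log(1+1/k).
$$
On the other hand, $\mathcal E(\nu_i,\nu_i)=\log(|z_i|/k)$, and
$\mathcal E(\nu_i,\nu_l)\ge\log|z_i-z_l|$ by subharmonicity. The assertion
follows.
\end{proof}

\section{The regulator of a subgroup of $L^*$}

\subsection{The number of points with a given mean distance}

For a finite nonempty set $A\subset L^*$, put
$D(A)=|A|^{-2}\sum_{a,b\in A}d(a,b)$. This is $D(\ell(a))$ for a uniformly
distributed $a\in A$.

\begin{THM}\label{T:count}
Let $T\ge1$, and let $d(a,b)\le T$ for all $a,b\in A$. Then
$$
|A|\le350\,T\,(T+n)\log(3T+3n)\,e^{D(A)} .
$$
\end{THM}

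\begin{proof}
Put $N=|A|$, $M=T+n$, $m=M\log3M$, and $\delta=17Tm/N$. We may assume that
$\delta\le1$. Fix an archimedean place $v_0$ and regard $A$ as a subset of
$\RR^*$ or $\CC^*$ by means of this place. The coordinates of $\ell(a/b)$ have
zero sum, so each of them is at most $d(a,b)$ in absolute value. Hence the
numbers $\log|a|_{v_0}$ lie in an interval of length $T/n_{v_0}$.

We divide $A$ into cells. If $v_0$ is real, a cell is specified by the sign of
$a$ and an interval of length $\delta$ for $\log|a|$. There are at most
$2(T/\delta+1)$ such cells. If $v_0$ is complex, a cell is a square with side
$\eta=\sqrt{\delta/2}$ in the coordinates $(\log|a|,\arg a)$. There are at most
$(T/(2\eta)+1)(2\pi/\eta+1)$ such cells. In both cases the number $Q$ of
nonempty cells $A_1,\dots,A_Q$ satisfies $Q\le17T/\delta=N/m$. Since
$|1-e^{-z}|\le|z|$ for $\operatorname{Re}z\ge0$, two points of one cell satisfy
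\begin{equation}\label{cell}
\Bigl(\frac{|a-b|_{v_0}}{\max(|a|_{v_0},|b|_{v_0})}\Bigr)^{n_{v_0}}\le\delta .
\end{equation}

Let $k_i=|A_i|$, and sum \eqref{prod} over the ordered pairs of distinct points
of $A_i$. At $v_0$ we use \eqref{cell}, and at the other archimedean places we
use Proposition~\ref{P:Remak}. The contribution of the finite places is
nonnegative. After division by $k_i$ we obtain
$$
k_iD(A_i)\ge(k_i-1)\log(1/\delta)-n\log(ek_i).
$$
By Proposition~\ref{P:concave}, $ND(A)\ge\sum k_iD(A_i)$. Further,
$$
\sum_i\log(ek_i)\le Q\log\frac{eN}Q\le\frac Nm\log(em),
$$
because $Q\log(eN/Q)$ increases for $Q\le N$. Therefore
$$
D(A)\ge\Bigl(1-\frac1m\Bigr)\log\frac1\delta-\frac nm\log(em).
$$
Since $D(A)\le T$, $\log(em)\le2\log3M$, and $m>3$, it follows that
$$
\log\frac1\delta\le D(A)+\frac{T+n\log(em)}{m-1}
\le D(A)+\frac{2m}{m-1}\le D(A)+3 .
$$
Thus $N\le17e^3\,Tm\,e^{D(A)}$.
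\end{proof}

\subsection{The choice of a Euclidean norm}

Let $U$ have rank $j\ge1$, and let $S$ be the finite set of places at which
$W$ is not identically zero. Given a Euclidean norm $|\cdot|$ on $W$, write
$y_v=c_v\langle u_v,y\rangle$ for $v\in S$, where $c_v>0$ and $|u_v|=1$. We
call the norm \emph{admissible} if
\begin{equation}\label{adm}
\sum_{v\in S}c_v\le j\qquad\text{and}\qquad
\|y\|_1\le\sqrt j\,|y|\quad\text{for all }y\in W .
\end{equation}

\begin{PROP}\label{P:Lewis}
There is an admissible norm for which $\covol\ell(U)\le\Delta(U)$.
\end{PROP}

\begin{proof}
We use the position of Lewis \cite{Le}. Consider the $S\times j$ matrices $R$
whose columns lie in $W$ and whose rows $r_v$ satisfy $\sum|r_v|=j$. Choose one
for which the determinant of the columns, in a fixed basis of $W$, has maximal
absolute value, and declare these columns orthonormal. Then $c_v=|r_v|$. The
function $\log|\det R|-j\log\sum|r_v|$ is invariant under scaling and is
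maximal at $R$. Differentiating it along $R(1+tH)$, for an arbitrary
$j\times j$ matrix $H$, we get
$$
\sum_v c_v\,u_v\otimes u_v=\mathrm{Id}.
$$
This identity and the Cauchy--Schwarz inequality give \eqref{adm}. Put
$c_I=\prod_{v\in I}c_v$ and $u_I=(u_v)_{v\in I}$. We have $|\det u_I|\le1$, so
the Cauchy--Binet formula gives
$$
\frac{\Delta(U)}{\covol\ell(U)}=\sum_{|I|=j}c_I|\det u_I|
\ge\sum_{|I|=j}c_I(\det u_I)^2=1 .
$$
\end{proof}

\subsection{Averaging over the diagonal currents}

\begin{THM}\label{T:avg}
For every $j\ge1$ and every admissible norm,
\begin{equation}\label{avg}
\covol\ell(U)\ge
\frac{w(U)\,\varkappa^{\,j}}{2800\,j^{3/2}(n+2j)\log(3n+6j)} .
\end{equation}
In particular, the same lower bound holds for $\Delta(U)$.
\end{THM}

\begin{proof}
Let $G$ be a standard Gaussian vector in $W$, and let $\rho_j=\EE|G|$. From
$\rho_j\le\sqrt j$ and $\rho_j\rho_{j+1}=j$ we get $\rho_j\ge j/\sqrt{j+1}$.
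Let $B\subset W$ be the ball of radius $\sqrt\pi\rho_j$ about $0$. By
Stirling's formula,
\begin{equation}\label{vol}
\vol B=\frac{\pi^j\rho_j^{\,j}}{\Gamma(j/2+1)}
\ge\frac{\pi^j(2e)^{j/2}}{e^{2/3}\sqrt{\pi j}}
\ge\frac{(e\varkappa)^j}{4\sqrt j}.
\end{equation}
By \eqref{adm}, $\frac12\|y-y'\|_1\le2j$ for $y,y'\in B$.

Let $Y$ be uniformly distributed in $B$, and let $\theta$ be uniformly
distributed on the unit sphere. For a convex function $f$, the function
$t\mapsto\EE f(t\theta)$ is even and convex. Hence
$\EE f(Y)\le\EE f(\sqrt\pi\rho_j\theta)\le\EE f(\sqrt\pi\,G)$. Applying this to
$Y$ and to $Y'$, we find that
$$
\EE|\langle u_v,Y-Y'\rangle|\le\sqrt\pi\,\EE|\langle u_v,G-G'\rangle|=2 .
$$
Therefore $D(Y)\le\sum c_v\le j$.

For $x$ in a fundamental domain $\Omega$ of $\ell(U)$ in $W$, put
$$
A_x=\{a\in U:\ x+\ell(a)\in B\},\qquad
dP(x)=\frac{|A_x|\,dx}{w(U)\vol B}.
$$
Then $P$ is a probability measure on $\Omega$. If $x$ has the law $P$ and $a$
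is uniformly distributed in $A_x$, then $x+\ell(a)$ is uniformly distributed in
$B$. Proposition~\ref{P:concave} gives $\int D(A_x)\,dP\le j$. By Jensen's
inequality,
$$
\int\log|A_x|\,dP\ge-\log\int\frac{dP}{|A_x|}
\ge\log\frac{w(U)\vol B}{\covol\ell(U)} .
$$
Now apply Theorem~\ref{T:count} with $T=2j$ to each nonempty $A_x$, take
logarithms, and integrate. We obtain
$$
\frac{w(U)\vol B}{\covol\ell(U)}\le700\,j\,(n+2j)\log(3n+6j)\,e^{j}.
$$
Together with \eqref{vol} this gives \eqref{avg}. The last assertion follows
from Proposition~\ref{P:Lewis}.
\end{proof}

\subsection{The bound independent of the field}

\begin{THM}\label{T:sub}
There is an absolute constant $c>0$ such that
$\Delta(U)\ge c\,j^{-5}\varkappa^{\,j}$ for every number field $L$ and every
finitely generated subgroup $U\subset L^*$ of rank $j\ge2$.
\end{THM}

\begin{proof}
For large $n$ we use the argument based on \eqref{AD}, for which we claim no
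novelty. By Proposition~\ref{P:Lewis} and \eqref{Mink}, there are independent
$y_1,\dots,y_j\in\ell(U)$ with $\prod\|y_i\|_1\le j^j\Delta(U)$. Multiplying
the inequalities \eqref{AD} with $k=2$ and $\varepsilon=1/3$ over all pairs, we
get $\Delta(U)\ge(c'n^{1/3}/j)^j$. So there is an absolute constant $C$ such
that $\Delta(U)\ge\varkappa^j$ whenever $n\ge Cj^3$.

If $n<Cj^3$, the denominator in \eqref{avg} is $O(j^{9/2}\log j)$, and we apply
Theorem~\ref{T:avg}.
\end{proof}

\begin{COR*}
Inequality \eqref{RV} holds with $c_1=5/2$ for all decomposable vectors of
degree $j\ge2$. The conjecture of Rodriguez Villegas for subgroups is therefore
equivalent to Lehmer's conjecture.
\end{COR*}

\subsection{Relative regulators}

Let $K\subset L$, and let $U$ be the group of units of $L$ whose norm to $K$ is
a root of unity. If $p_u$ is the number of places of $L$ over an archimedean
place $u$ of $K$, then $U$ has rank $j=\sum(p_u-1)$. The coordinates of any
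$y\in\ell(U)$ over each $u$ have zero sum. Hence the nonzero minors in
$\Delta(U)$ are those obtained by omitting one place over each $u$, and they
have the same absolute value. This value is the relative regulator $\Reg(L/K)$.
It satisfies $\Reg(L/K)\le\Reg(L)/\Reg(K)$, see \cite{CF}.

\begin{THM}\label{T:rel}
There is an absolute constant $c>0$ such that $\Reg(L/K)\ge c\,(4/3)^j$ for
$j\ge2$, and $\Reg(L/K)\ge c\,(4/3)^{[L:\QQ]/4}$ for $[L:K]\ge3$.
\end{THM}

Indeed, $\Delta(U)=\Reg(L/K)\prod p_u\le2^j\Reg(L/K)$ and $\varkappa/2>4/3$, so
the first inequality follows from Theorem~\ref{T:sub}. If $[L:K]\ge3$, then
$p_u-1\ge n_u[L:K]/4$ for every $u$, and hence $j\ge n/4$. The case $j=1$ then
requires $n\le4$ and is covered by Theorem~\ref{T:avg}.

\section{The commutative model of the lattice of invariant tensors}

\subsection{The lattice $\SP_{k,m}$}

Let $N=km$. Give $(\ZZ^k)^{\otimes N}$ the standard Euclidean norm, and put
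$$
\delta_k=\sum_{\pi\in S_k}\sgn(\pi)\,e_{\pi(1)}\otimes\dots\otimes e_{\pi(k)} .
$$
Denote by $\SP_{k,m}$ the sublattice generated by the images of
$\delta_k^{\otimes m}$ under all permutations of the $N$ factors. We put
$\SP_{k,0}=\ZZ$. By classical invariant theory \cite{GW},
$\SP_{k,m}\otimes\CC$ is the space of all $SL_k$-invariant tensors. It is the
irreducible $S_N$-module corresponding to the diagram with $k$ rows of length
$m$.

\begin{PROP}\label{P:ss}
Any tensor product of lattices $\SP_{k,m}$ and their duals is semistable. It
remains semistable after extension of scalars to $\OO_K$ and multiplication by
a Hermitian line bundle.
\end{PROP}

Indeed, the product of the corresponding symmetric groups acts on it
isometrically and absolutely irreducibly.

\begin{PROP}\label{P:maps}
For a Hermitian bundle $V$ of rank $k$, there are canonical contractions
\begin{equation}\label{maps}
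\SP_{k,m}\otimes(\det V)^{\otimes m}\longrightarrow V^{\otimes km}
\longrightarrow\SP_{k,m}^\vee\otimes(\det V)^{\otimes m}.
\end{equation}
Over $K$, the image of the first map is the space of $SL(V)$-invariant tensors,
and every $SL(V)$-invariant linear functional factors through the second.
\end{PROP}

Indeed, given a basis $v_1,\dots,v_k$, send
$t\otimes(v_1\wedge\dots\wedge v_k)^{\otimes m}$ to the tensor obtained from
$t$ by the substitution $e_i\mapsto v_i$. This does not depend on the basis,
since $GL_k$ acts on $t$ by $\det^m$. Local integral bases show that the map is
integral, and orthonormal bases show that it is isometric. The second map is
the transpose of the first map for $V^\vee$.

\subsection{The density of the integral structure}

The commutative subalgebra of $\CC[S_N]$ generated by the centers of
$\CC[S_1],\dots,\CC[S_N]$ has simple spectrum in $\SP_{k,m}\otimes\CC$. Its
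spectrum is the set $\mathcal T$ of standard tableaux of the rectangular shape.
In the resulting commutative model there is an orthonormal basis $v_T$,
$T\in\mathcal T$, in which the transposition $s_i=(i,i+1)$ acts by Young's
formula (see \cite{OV})
\begin{equation}\label{Young}
s_iv_T=d^{-1}v_T+\sqrt{1-d^{-2}}\;v_{s_iT}.
\end{equation}
Here $d$ is the content of the box of $i+1$ minus the content of the box of
$i$, the content of a box being its column number minus its row number. The
second term is absent if $s_iT$ is not standard.

Let $a(t)$ be the row of $T$ containing $t$, and let $\lambda_a(t)$ be the
number of entries less than $t$ in row $a$. Put
\begin{equation}\label{gamma}
\gamma_T=\prod_{t=1}^N\ \prod_{b=a(t)+1}^k
\Bigl(1+\frac1{\lambda_{a(t)}(t)-\lambda_b(t)+b-a(t)}\Bigr).
\end{equation}
The following estimate is a form of the determinant formula of James and Murphy
\cite{JM}.

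\begin{PROP}\label{P:gram}
We have $\covol\SP_{k,m}\le\prod_{T\in\mathcal T}\gamma_T^{1/2}$.
\end{PROP}

\begin{proof}
Let $T_0$ be the tableau filled column by column. By \eqref{Young}, $v_{T_0}$
is skew-symmetric in each of the $m$ consecutive blocks of $k$ factors. Hence
$\delta_k^{\otimes m}$ is a multiple of $v_{T_0}$, and its squared norm is
$(k!)^m$.

An inversion of $T$ is a pair of boxes $(x,y)$ with $T_0(x)<T_0(y)$ and
$T(x)>T(y)$. Let $l(T)$ be the number of inversions. If $T\ne T_0$, then for
some $i$ the tableau $s_iT$ is standard and has the same inversions except the
one formed by the boxes of $i+1$ and $i$. Let $g_T$ be the permutation taking
$T_0$ to $T$. By \eqref{Young} and induction on $l(T)$, the vector
$g_T\delta_k^{\otimes m}$ is a combination of $v_T$ and of the $v_{T'}$ with
$l(T')<l(T)$. The squared modulus of the coefficient of $v_T$ equals
\begin{equation}\label{coef}
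(k!)^m\prod_{(x,y)}\bigl(1-d(x,y)^{-2}\bigr),
\end{equation}
where $(x,y)$ runs over the inversions and $d(x,y)$ is the difference of the
contents.

Fix $y$, and put $t=T(y)$, $a=a(t)$, and $\lambda=\lambda(t)$. The boxes $x$
forming an inversion with $y$ lie in the rows $b>a$, and in row $b$ they occupy
the columns $\lambda_b+1,\dots,\lambda_a$. With $q=\lambda_a-\lambda_b+b-a$,
the contribution of row $b$ is
$$
\prod_{d=b-a+1}^{q}(1-d^{-2})=\frac{b-a}{b-a+1}\Bigl(1+\frac1q\Bigr).
$$
Each row contains $m$ boxes $y$, and $\prod_{a<b}(b-a)/(b-a+1)=1/k!$. So
\eqref{coef} equals $\gamma_T$. By triangularity, the vectors
$g_T\delta_k^{\otimes m}$ generate a sublattice of finite index in $\SP_{k,m}$
whose covolume is $\prod\gamma_T^{1/2}$.
\end{proof}

\subsection{The slope of $\SP_{k,m}$}

The density $\gamma_T$ may be exponentially large; for example,
$\gamma_{T_0}=(k!)^m$. For a typical tableau, however, the rows have very
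different lengths most of the time.

\begin{THM}\label{T:slope}
For fixed $k$, we have $\mu(\SP_{k,m})=o(m)$ as $m\to\infty$.
\end{THM}

\begin{proof}
A sublattice of a standard lattice has covolume at least $1$, so
$\mu(\SP_{k,m})\le0$. By Proposition~\ref{P:gram}, $-2\mu(\SP_{k,m})$ does not
exceed the mean of $\log\gamma_T$ over $\mathcal T$. Put $\psi(x)=1/(1+|x|)$.
By \eqref{gamma},
$$
\log\gamma_T\le\sum_{a<b}Z_{ab},\qquad
Z_{ab}=\sum_{t=1}^N\psi\bigl(\lambda_a(t)-\lambda_b(t)\bigr).
$$
It suffices to show that the mean of each $Z_{ab}$ is $o(N)$.

Identify a tableau with the word $a(1)\dots a(N)$. The definition of $Z_{ab}$
makes sense for all $k^N$ words. By the hook formula,
$$
|\mathcal T|=\frac{N!\,\prod_{i=0}^{k-1}i!}{\prod_{i=0}^{k-1}(m+i)!}
\ge\frac{k^N}{(N+1)^k(m+k)^{k^2}} .
$$
For a uniformly distributed word, $x_t=\lambda_a(t)-\lambda_b(t)$ is a random
walk with independent, identically distributed, nonconstant steps. Fix
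$\varepsilon>0$. The largest atom of the sum of $s$ steps tends to zero as
$s\to\infty$. So we can choose $s$, independent of $N$, such that
$\EE(\psi(x_{t+s})\mid x_1,\dots,x_t)\le\varepsilon$ for all $t$.

Within each residue class of $t$ modulo $s$, the differences between
$\psi(x_{t+s})$ and these conditional expectations form a martingale difference
sequence. It is bounded by $1$ and has at most $N/s$ terms. Azuma's inequality
gives
$$
\operatorname{Prob}\{Z_{ab}>s+2\varepsilon N\}\le s\,e^{-\varepsilon^2N/(2s)} .
$$
The tableaux form a fraction of all words that is only polynomially small.
Hence the proportion of tableaux with $Z_{ab}>s+2\varepsilon N$ tends to zero.
Since $Z_{ab}\le N$, the mean of $Z_{ab}$ over $\mathcal T$ is at most
$2\varepsilon N+o(N)$.
\end{proof}

\begin{REM*}
For $k=2$, the Gram determinant in question is the meander determinant studied
in \cite{DGG}.
\end{REM*}

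\section{Tensor products of Hermitian bundles}

\subsection{The choice of flags}

Let $E$ and $F$ be Hermitian bundles over $K$, and let $M\subset E\otimes F$ be
a subbundle of rank $r\ge1$. Let $x\in(E\otimes F)^{\otimes r}\otimes K$ be the
skew-symmetrization of a basis of $M\otimes K$. In this subsection we work over
an algebraic closure of $K$.

A choice of bases of $E$ and $F$ determines a maximal torus of
$GL(E)\times GL(F)$ and the set of weights occurring in $x$. Each weight is a
vector in $\ZZ^{\rk E}\times\ZZ^{\rk F}$ with nonnegative coordinates, and each
of its two halves has sum $r$. Let $\beta$ be the point of the convex hull of
these weights nearest to the origin. It is rational, and every weight $\gamma$
of $x$ satisfies
\begin{equation}\label{half}
\langle\gamma,\beta\rangle\ge|\beta|^2 .
\end{equation}
Only finitely many sets of weights are possible. We choose the bases so that
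$|\beta|$ is maximal.

Let $H\subset GL(E)\times GL(F)$ be the block diagonal subgroup whose blocks
consist of the basis vectors of $E$, or of $F$, with equal coordinates of
$\beta$. If $q\beta$ is integral, it is a character of $H$. The next lemma is a
form of the results of Kempf \cite{Ke} and of Ramanan and Ramanathan \cite{RR}.

\begin{LEM*}
There are arbitrarily large $q$ such that $q\beta$ is integral and there is a
linear functional $\phi$ on $(E\otimes F)^{\otimes rq}$ with
$\phi(x^{\otimes q})\ne0$ and $\phi(hz)=h^{q\beta}\phi(z)$ for all $h\in H$
and all $z$.
\end{LEM*}

\begin{proof}
Let $h\in H$. The weights of $hx$ still satisfy \eqref{half}. By the maximality
of $|\beta|$, their convex hull contains a point of norm at most $|\beta|$. The
only such point in the half-space \eqref{half} is $\beta$.

Choose $q_0$ with $q_0\beta$ integral, and consider $z=x^{\otimes q_0}$ in the
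representation of $H$ twisted by the character $-q_0\beta$. We have shown that,
for every $h\in H$, the convex hull of the weights of $hz$ contains $0$. By the
Hilbert--Mumford criterion \cite{MFK}, some homogeneous $H$-invariant
polynomial of positive degree $p$ does not vanish at $z$. Its polarization is
the required functional for $q=pq_0$. Tensor powers of this functional give all
multiples of $pq_0$.
\end{proof}

\subsection{The slope inequality}

\begin{THM}\label{T:Bost}
For all nonzero Hermitian bundles $E$ and $F$ over a number field,
$$
\mu_{\max}(E\otimes F)=\mu_{\max}(E)+\mu_{\max}(F).
$$
In particular, a tensor product of semistable bundles is semistable.
\end{THM}

\begin{proof}
The inequality $\ge$ follows by taking the tensor product of two subbundles of
maximal slope. It remains to bound $\mu(M)$ for $M\subset E\otimes F$. After a
finite extension of $K$, we may assume that the bases chosen above are defined
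over $K$.

Let $\alpha_1>\dots>\alpha_p\ge0$ be the distinct coordinates of the first half
of $\beta$. Let $E^{(a)}\subset E$ be the saturated subbundle spanned over $K$
by the basis vectors with coordinate at least $\alpha_a$, and let $E^{(0)}=0$.
Give $E_a=E^{(a)}/E^{(a-1)}$ the quotient norms, and put $e_a=\rk E_a$. Then
$\sum\alpha_ae_a=r$. With $\alpha_{p+1}=0$, summation by parts gives
\begin{equation}\label{Abel}
\sum_a\alpha_ae_a\,\mu(E_a)
=\sum_a(\alpha_a-\alpha_{a+1})\rk E^{(a)}\,\mu(E^{(a)})
\le r\,\mu_{\max}(E).
\end{equation}
Define $\alpha'_b$, $F_b$, and $f_b$ in the same way for $F$. They satisfy the
analogue of \eqref{Abel}.

Take $q$ and $\phi$ from the lemma, and put $N=rq$. A splitting of the two
flags decomposes $E^{\otimes N}\otimes F^{\otimes N}$ into the summands
$$
G_{\mathbf w}=E_{a_1}\otimes\dots\otimes E_{a_N}\otimes
F_{b_1}\otimes\dots\otimes F_{b_N},\qquad
\mathbf w=(a_1,\dots,a_N;b_1,\dots,b_N).
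$$
We call $\sum_i(\alpha_{a_i}+\alpha'_{b_i})$ the level of $\mathbf w$. Let $P$
be the sum of the summands of level at least $q|\beta|^2$. A change of the
splitting alters an element of $G_{\mathbf w}$ by terms of strictly greater
level. Hence $P$ does not depend on the splitting, and neither does the
projection $P\to G_{\mathbf w}$ when $\mathbf w$ has level exactly
$q|\beta|^2$. A splitting over $\OO_K$ shows that $P$ is saturated and that
this projection is integral. An orthogonal splitting at each embedding of $K$
shows that the projection is a contraction.

By \eqref{half}, $x^{\otimes q}$ lies in $P\otimes K$, and so do its images
under $S_N$. These images span the $SL(M)$-invariant tensors in $M^{\otimes N}$.
So the first map in \eqref{maps} gives a contraction
$$
\mathcal A=\SP_{r,q}\otimes(\det M)^{\otimes q}\longrightarrow P ,
$$
whose image over $K$ contains $x^{\otimes q}$.

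Now use the splitting defined by our bases. The action of the center of $H$
shows that $\phi$ vanishes on $G_{\mathbf w}$ unless each $a$ occurs
$q\alpha_ae_a$ times among the $a_i$ and each $b$ occurs $q\alpha'_bf_b$ times
among the $b_i$. Such a word has level $q|\beta|^2$. On the corresponding
summand, $\phi$ is invariant under all the groups $SL(E_a)$ and $SL(F_b)$. By
Proposition~\ref{P:maps}, it factors through a contraction from $G_{\mathbf w}$
to
$$
\mathcal B=\bigotimes_a\Bigl(\SP^\vee_{e_a,q\alpha_a}\otimes
(\det E_a)^{\otimes q\alpha_a}\Bigr)\otimes
\bigotimes_b\Bigl(\SP^\vee_{f_b,q\alpha'_b}\otimes
(\det F_b)^{\otimes q\alpha'_b}\Bigr).
$$
Since $\phi(x^{\otimes q})\ne0$, the composite contraction
$\mathcal A\to P\to G_{\mathbf w}\to\mathcal B$ is nonzero for at least one
such $\mathbf w$.

Both $\mathcal A$ and $\mathcal B$ are semistable by Proposition~\ref{P:ss}.
Hence $\mu(\mathcal A)\le\mu(\mathcal B)$. By Theorem~\ref{T:slope}, this means
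that
$$
qr\,\mu(M)\le q\sum_a\alpha_ae_a\,\mu(E_a)
+q\sum_b\alpha'_bf_b\,\mu(F_b)+o(q).
$$
Divide by $qr$, let $q\to\infty$, and apply \eqref{Abel}. We obtain
$\mu(M)\le\mu_{\max}(E)+\mu_{\max}(F)$.
\end{proof}

\section{Nondecomposable vectors}

We return to the lattice $\Lambda=\ell(\OO_L^*)\subset\RR^S$, where $S$ is now
the set of archimedean places. Note that $|S|\le n$.

\begin{THM}\label{T:all}
Let $\omega$ be an arbitrary nonzero element of $\bigwedge^j\Lambda$. If $j=2$,
then $\|\omega\|_1\ge c$ with an absolute constant $c>0$. If $j\ge3$, then
$\|\omega\|_1\ge c(j)\,n^{1/7}$, where $c(j)>0$ depends only on $j$.
\end{THM}

\begin{proof}
Let $j=2$. By the normal form of an integral skew-symmetric matrix,
$\omega=\sum_{i=1}^md_i\,y_{2i-1}\wedge y_{2i}$ with independent
$y_1,\dots,y_{2m}\in\Lambda$ and positive integers $d_i$. The exterior power
$\omega^m$ is a nonzero integral multiple of $y_1\wedge\dots\wedge y_{2m}$. The
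norm $\|\cdot\|_1$ is submultiplicative, so Theorem~\ref{T:sub} gives
$\|\omega\|_1^m\ge c_0(5/2)^{2m}$. The first assertion follows.

Let $j\ge3$, $\varepsilon=1/(84j)$, and $k_0=84j$. Below, $c$ denotes various
positive constants depending only on $j$. Let $y_0$ be a nonzero vector of
$\Lambda$ with minimal $\|y_0\|_1$. Introduce on $\RR^S$ the Euclidean norm
$$
|y|^2=\sum_vy_v^2+\Bigl(\sum_v\sgn(y_{0,v})\,y_v\Bigr)^2 .
$$
We have $|y|\ge n^{-1/2}\|y\|_1$ for all $y$, and $|y_0|\ge\|y_0\|_1$. The
coordinate vectors have norm at most $\sqrt2$.

Let $F\subset\Lambda$ have rank $k\ge2$, and put $k'=\min(k,k_0)$. Choose
$y_1,\dots,y_k\in F$ as in \eqref{Mink}, and multiply the inequalities
\eqref{AD} over all subsets of $k'$ of these vectors. We obtain
\begin{equation}\label{sublat}
\sqrt k\,(\covol F)^{1/k}\ge c\,n^{1/2-1/k'-\varepsilon}.
\end{equation}
It follows that $(\covol F)^{1/k}\ge c\,n^{-2\varepsilon}$: for $k\ge k_0$ we
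use $k\le n$, and for $k<k_0$ we use $k'\ge2$.

The same bound holds in rank one. If $y\ne0$ is proportional to $y_0$, then
$|y|\ge\|y_0\|_1\ge c\,n^{-\varepsilon}$ by \eqref{AD}. Otherwise
$\|y\|_1^2\ge\|y\|_1\|y_0\|_1\ge c\,n^{1-\varepsilon}$, so again
$|y|\ge c\,n^{-\varepsilon}$. Thus
$e^{-\mu_{\max}(\Lambda)}\ge c\,n^{-2\varepsilon}$. By Theorem~\ref{T:Bost},
every sublattice $F'\subset\Lambda^{\otimes(j-1)}$ of rank $k$ satisfies
\begin{equation}\label{tens}
(\covol F')^{1/k}\ge c\,n^{-2(j-1)\varepsilon}.
\end{equation}

Let $\widetilde\omega\in\Lambda^{\otimes j}$ be the skew-symmetric tensor
corresponding to $\omega$, so that
$|\widetilde\omega|\le j!\,2^{j/2}\|\omega\|_1$. As an element of
$\Lambda\otimes\Lambda^{\otimes(j-1)}$, it has rank $k\ge j\ge3$. It lies in
$F\otimes F'$ for saturated sublattices $F$ and $F'$ of rank $k$, and in their
bases it is given by a nonsingular integral matrix. Hence the product of its
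singular values is at least $\covol F\cdot\covol F'$. By the inequality of the
means, \eqref{sublat}, and \eqref{tens},
$$
|\widetilde\omega|\ge\sqrt k\,(\covol F\cdot\covol F')^{1/k}
\ge c\,n^{1/6-2j\varepsilon}=c\,n^{1/7}.
$$
\end{proof}

\section{Appendices}

\subsection{Euclidean covolumes}

Bertrand's question concerns the Euclidean norm $\|\omega\|_2$. Let $U$ have
rank $j$, and let $s$ be the number of places at which $\ell(U)$ is not
identically zero. The norm $|y|=(s/j)^{1/2}\|y\|_2$ is admissible. Indeed, the
squared Euclidean norms of the coordinate functionals on $W$ have sum $j$, and
both conditions \eqref{adm} follow from the Cauchy--Schwarz inequality. For a
basis $y_1,\dots,y_j$ of $\ell(U)$, Theorem~\ref{T:avg} gives
$$
\|y_1\wedge\dots\wedge y_j\|_2\ge
\frac{w(U)\,(\varkappa^2j/s)^{j/2}}{2800\,j^{3/2}(n+2j)\log(3n+6j)} .
$$
Since $\varkappa^2>7$, the Euclidean covolume of a group of units of rank at
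least $(r_1+r_2)/7$ grows exponentially with the degree. Here $r_1$ and $r_2$
are the numbers of real and complex places.

\subsection{Remarks on sharpness}

The coefficient of $D(A)$ in the exponent in Theorem~\ref{T:count} cannot be
decreased. For $A=\{1,\dots,N\}\subset\QQ^*$, we have $D(A)\le\log N$, and we
may take $T=1+\log N$.

In an infinite class field tower the regulator grows at most exponentially with
the degree. So the order of growth in Theorem~\ref{T:sub} is the right one. We
do not claim that $\varkappa$ is the best constant.

The proof of Theorem~\ref{T:all} embeds $\bigwedge^j\Lambda$ in
$\Lambda^{\otimes j}$, which costs a power of $j!$. To obtain \eqref{RV} for
nondecomposable vectors uniformly in $j$, one would have to avoid this loss. We
do not know how to do so.

\end{document}
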